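\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\mesh}{\mathcal T}
\newcommand{\edges}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\xs}{\overline x_\sigma}
\newcommand{\ub}{\overline u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\diam}{diam}

\title[Error bounds of order one half for degenerate convection--diffusion]{Error bounds of order one half for the\\ Two Point Flux Approximation of\\ degenerate convection--diffusion equations}
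\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the implicit monotone finite volume scheme with two-point diffusion fluxes for the equation $\partial_tu+\dv f(u)=\Delta A(u)$ with periodic boundary conditions. The functions $f$ and $A$ are only Lipschitz continuous, and $A$ is nondecreasing and may be constant on intervals.
If $u_0$ is bounded and of bounded variation and $\Delta A(u_0)$ is a measure, we prove that the $L^1$ error on regular admissible meshes is $O(h^{1/2}+k^{1/2})$, where $h$ is the mesh size and $k$ the time step, up to the square root of a logarithm in dimension $d\ge2$. The exponent $1/2$ is optimal. The previously known exponents, obtained on uniform Cartesian grids, were $1/3$ in one dimension and $2/(19+d)$ in dimension $d$.
The proof compares the discrete diffusion flux with the normal component of the exact one, level set by level set. Estimates on an auxiliary semi-discrete problem are given in an appendix.
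\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Models of two-phase flow in porous media, of sedimentation and of phase change lead to equations of the form
\begin{equation}\label{eq:pb}
\partial_t\ub+\dv f(\ub)-\Delta A(\ub)=0,\qquad \ub(0,\cdot)=u_0,
\end{equation}
where $A$ is nondecreasing but may be constant on whole intervals. The equation is then hyperbolic in a region which depends on the solution. Shocks may appear, and the relevant solution is the entropy solution \cite{VH,Carrillo,CP}. The usual discretization combines a monotone flux for the convection with the two-point flux approximation (TPFA) for the diffusion. Its convergence on admissible meshes was proven by Eymard, Gallou\"et, Herbin and Michel \cite{EGHM}, by a compactness argument which gives no rate.

Let us recall what is known about the $L^1$ error for data of bounded variation. When $A=0$, Kuznetsov \cite{Kuz} obtained the order $h^{1/2}$ on Cartesian grids, and this order is sharp \cite{Sabac}. On unstructured meshes the classical estimate is of order $h^{1/4}$ \cite{CCL,book}, and the order $h^{1/2}$ holds for linear fluxes \cite{MV}. When $A\neq0$, adding a viscosity $\kappa$ to \eqref{eq:pb} changes the solution by $O(\kappa^{1/2})$ \cite{CG,EK} (see \cite{EGH02} for a weaker rate in bounded domains). This suggests that monotone schemes should again be of order $h^{1/2}$. The available estimates, which concern uniform Cartesian grids of the whole space, are weaker:
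\[
h^{1/11}\ \text{ for }d=1\ \cite{KKR},\qquad
h^{1/3}\ \text{ for }d=1\ \cite{KRS1},\qquad
h^{2/(19+d)}\ \text{ in dimension }d\ \cite{KRS2}.
\]
To our knowledge, the order $1/2$ was open even in one dimension, and no a priori rate was known for \eqref{eq:pb} with strongly degenerate diffusion on general admissible meshes.

This paper establishes, in the periodic setting, an error estimate which
\begin{itemize}
\item[-] has the optimal order $1/2$, up to the square root of a logarithm if $d\ge2$,
\item[-] holds on all regular admissible meshes, including Vorono\"{\i} meshes,
\item[-] only requires $f$ and $A$ to be Lipschitz continuous,
\item[-] and assumes no relation between the time step and the mesh size.
\end{itemize}

Our starting point is the analysis of the TPFA scheme for the Laplace problem by Eymard, Gallou\"et and Herbin \cite{EGH24}. The scheme provides no strongly convergent gradient of its own, and their idea is to compare only normal components. The difference quotient $t_\sigma$ across a face $\sigma$ with unit normal $n$ is compared with $n\cdot\nabla W$, where $W$ is the exact solution. What remains is a conformity error, which can be handled without extra regularity.

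We carry this idea into the doubling of variables of \cite{Kuz,Carrillo}, with $W=A(v)$ and $v$ a viscous approximation of $\ub$. Each face crossed by a level set of the discrete solution then contributes a nonnegative term $(t_\sigma-n\cdot\nabla W)^2/t_\sigma$. The conformity error is now tested against the indicator function of that level set. It is therefore of size
\begin{equation}\label{eq:introerr}
h\,|D^2W|\times(\text{local perimeter of a level set of the discrete solution}),
\end{equation}
and no useful bound on this perimeter is available. The main step of the paper is to absorb \eqref{eq:introerr} instead of estimating it. We shorten the vector $\nabla W$ by an amount which is $O(h\|D^2W\|_{L^1})$ in $L^1$, and we show that the dissipation released in this way dominates \eqref{eq:introerr} at every level. The construction is in the spirit of Lipschitz truncation \cite{AF}. The convection terms are also treated by absorption, as was done in \cite{MV} for linear fluxes. For this purpose we add to the equation of $v$ a nonlocal viscosity, of the kind studied in \cite{KU}, whose range is of order $h$.

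The scheme is described in Section \ref{sec:scheme}. The error estimate is stated and proven in Section \ref{sec:conv}, and Section \ref{sec:concl} lists the questions left open. The properties of $v$, which rely on classical arguments, are proven in Appendix \ref{sec:app}.

\section{The finite volume scheme for the degenerate problem}\label{sec:scheme}

Let $d\ge1$, $\T=\R^d/\mathbb Z^d$ and $T>0$. Functions on $\T$ are identified with periodic functions on $\R^d$. We write $\|\cdot\|_q$ for the norm of $L^q(\T)$ and $\TV$ for the total variation. Integrals are over $\T$ unless otherwise indicated. We assume that
\begin{equation}\label{eq:hyp}
\begin{gathered}
f:\R\to\R^d\text{ and }A:\R\to\R\text{ are $\Lambda$-Lipschitz continuous},\quad A\text{ is nondecreasing},\\
u_0\in L^\infty(\T)\cap BV(\T).
\end{gathered}
\end{equation}
For $\kappa>0$, let $A_\kappa(s)=A(s)+\kappa s$, and let $S_\kappa(t)u_0$ be the weak solution of the uniformly parabolic problem obtained by replacing $A$ by $A_\kappa$ in \eqref{eq:pb}. The only property of the entropy solution $\ub$ that we use is that it is the vanishing viscosity limit \cite{VH,Carrillo,CP}:
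\begin{equation}\label{eq:vv}
S_\kappa(\cdot)u_0\to\ub\quad\text{in }C([0,T];L^1(\T))\text{ as }\kappa\to0 .
\end{equation}

The meshes are the periodic counterpart of those of \cite{book,EGH24}.

\begin{definition}[Admissible meshes]\label{def:mesh}
An admissible mesh $\mesh$ is a periodic and locally finite partition of $\R^d$, up to a null set, into bounded open convex polytopes $K$, together with a periodic family of points $x_K\in K$, such that:
\begin{enumerate}
\item[(i)] the boundary of $K$ is the union of a finite set $\edges_K$ of flat faces, each face $\sigma=K|L$ being the common boundary of two cells $K$ and $L$;
\item[(ii)] if $\sigma=K|L$, then $x_L-x_K=d_\sigma n_{K,\sigma}$, where $d_\sigma>0$ and $n_{K,\sigma}$ is the unit normal to $\sigma$ pointing out of $K$.
\end{enumerate}
We use the following notations:
\begin{itemize}
\item $|K|$ and $|\sigma|$ are the measures of $K$ and $\sigma$, and $\xs$ is the centre of gravity of $\sigma$;
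\item $d_{K,\sigma}$ is the distance from $x_K$ to the hyperplane containing $\sigma$;
\item $h_\sigma=\diam K+\diam L$ for $\sigma=K|L$, $h=\max_\sigma h_\sigma$ and $h_{\min}=\min_\sigma h_\sigma$;
\item $\theta>0$ is a number such that $d_{K,\sigma}\ge\theta h_\sigma$ for all $K$ and all $\sigma\in\edges_K$;
\item $\ell_\mesh=1$ if $d=1$, and $\ell_\mesh=1+|\log h_{\min}|$ if $d\ge2$.
\end{itemize}
The sums $\sum_K$ and $\sum_\sigma$ run over the cells and the faces of one period. A periodic family $(u_K)_K$ is identified with the function equal to $u_K$ in $K$.
\end{definition}

The divergence theorem gives, for every cell $K$ (see \cite{EGH06} for the second identity),
\begin{equation}\label{eq:geom}
\sum_{\sigma\in\edges_K}|\sigma|\,n_{K,\sigma}=0,\qquad
\sum_{\sigma\in\edges_K}|\sigma|\,n_{K,\sigma}\otimes(\xs-x_K)=|K|\,\mathrm I .
\end{equation}
Taking the trace of the second identity, we get
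\begin{equation}\label{eq:trace}
\sum_{\sigma\in\edges_K}|\sigma|\,h_\sigma\le\frac d\theta\,|K| .
\end{equation}

\begin{definition}[Monotone fluxes and discrete operators]
A monotone flux is a periodic family of functions $F_{K,\sigma}:\R^2\to\R$ which are $\Lambda$-Lipschitz continuous in each variable, nondecreasing in the first one and nonincreasing in the second one, and which satisfy
\[
F_{K,\sigma}(a,a)=f(a)\cdot n_{K,\sigma},\qquad F_{K,\sigma}(a,b)=-F_{L,\sigma}(b,a)\quad\text{for }\sigma=K|L.
\]
We set
\[
(\dv_\mesh F(u))_K=\frac1{|K|}\sum_{\sigma=K|L\in\edges_K}|\sigma|F_{K,\sigma}(u_K,u_L),\qquad
(\Delta_\mesh w)_K=\frac1{|K|}\sum_{\sigma=K|L\in\edges_K}|\sigma|\frac{w_L-w_K}{d_\sigma}.
\]
\end{definition}

Let $k=T/N$ and $t_n=nk$. The scheme reads
\begin{subequations}\label{eq:scheme}
\begin{align}
&u_K^0=\frac1{|K|}\int_Ku_0\dd x,\\
&\frac{u^n-u^{n-1}}k+\dv_\mesh F(u^n)-\Delta_\mesh A(u^n)=0,\qquad n=1,\dots,N.
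\end{align}
\end{subequations}
By monotonicity it has a unique solution, and $\|u^n\|_\infty\le\|u_0\|_\infty$ (see \cite{book,EGHM}). By conservativity, $\int u^n=\int u_0$.

\section{Convergence analysis}\label{sec:conv}

\subsection{An error estimate of optimal order}

\begin{thm}[Error bound for the degenerate problem]\label{thm:main}
Assume \eqref{eq:hyp}. Let $\mesh$ be an admissible mesh, $\ub$ the entropy solution of \eqref{eq:pb} on $\T$, and $(u^n)$ the solution of \eqref{eq:scheme}. If $\Delta A(u_0)$ is a finite measure, then
\begin{equation}\label{eq:main}
\max_{0\le n\le N}\|u^n-\ub(t_n)\|_1\le C\big((h\,\ell_\mesh)^{1/2}+k^{1/2}\big),
\end{equation}
where $C$ only depends on $d$, $\theta$, $\Lambda$, $T$, $\|u_0\|_\infty$, $\TV(u_0)$ and the total variation norm of the measure $\Delta A(u_0)$. Without the assumption on $\Delta A(u_0)$,
\begin{equation}\label{eq:mainBV}
\max_{0\le n\le N}\|u^n-\ub(t_n)\|_1\le C\big((h\,\ell_\mesh)^{1/3}+k^{1/4}\big),
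\end{equation}
where $C$ only depends on $d$, $\theta$, $\Lambda$, $T$, $\|u_0\|_\infty$ and $\TV(u_0)$.
\end{thm}

\begin{remark}[On optimality]
The exponents in \eqref{eq:main} cannot be improved. Take $d=1$, $A=0$, $f(s)=s$, and the upwind flux on a uniform grid of step $h'=h/2$. The scheme convolves $u^0$ with a probability distribution of variance $t_n(h'+k)$. By the central limit theorem, a jump of $u_0$ then produces an error of order $(h+k)^{1/2}$.
\end{remark}

\begin{remark}[On the hypotheses]
The condition on $\Delta A(u_0)$ is the natural one for $\ub$ to be Lipschitz continuous in time with values in $L^1$. It allows jumps of $u_0$ across the intervals where $A$ is constant. The mesh need not be quasi-uniform, and $\ell_\mesh=O(|\log h|)$ as $h\to0$ whenever $h_{\min}$ is bounded below by a power of $h$. Since $k$ is arbitrary, the limit $k\to0$ covers the semi-discrete scheme.
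\end{remark}

The theorem follows from two inequalities which do not involve time, one for the diffusion (Lemma \ref{lem:diff}) and one for the convection (Lemma \ref{lem:convec}). Both use the following kernel.

Let $\eta\ge0$ be a smooth even function supported in the unit ball, with integral $1$, and let $\eta_\rho=\rho^{-d}\eta(\cdot/\rho)$. Let $h\le\rho\le\eps$. We denote by $\omega^0$ the periodization of $c_d\,\eps^{-d}e^{-|y|/\eps}$, where $c_d$ is such that $\int\omega^0=1$, and we set
\[
\omega=\omega^0*\eta_\rho,\qquad \omega_K(z)=\omega(z-x_K).
\]
Then $\omega$ is smooth and even, and
\begin{equation}\label{eq:omega}
\int\omega=1,\qquad|\nabla\omega|\le\frac\omega\eps,\qquad
\iint\omega(z-x)|\varphi(z)-\varphi(x)|\dd z\dd x\le C\eps\TV(\varphi).
\end{equation}
In particular $\omega(y+y')\le e^{|y'|/\eps}\omega(y)$ and $e^{-1}\omega^0\le\omega\le e\,\omega^0$. Values of these kernels at points whose distance is at most a fixed multiple of $\rho$ are thus comparable, a fact that we use without further mention. With \eqref{eq:trace}, it gives
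\begin{equation}\label{eq:sums}
\sum_K|K|\,\omega_K+\sum_{\sigma=K|L}|\sigma|\,h_\sigma\,(\omega_K+\omega_L)\le C\quad\text{on }\T .
\end{equation}
In Sections \ref{sec:diff} and \ref{sec:convec}, $C$ and $c$ are positive constants which only depend on $d$, $\theta$ and $\Lambda$, unless otherwise stated.

\subsection{The diffusion terms}\label{sec:diff}

The first lemma does not involve the mesh. It constructs the shortened gradient announced in the introduction. We denote by $\mathcal H^{d-1}$ the Hausdorff measure, which is the counting measure if $d=1$.

\begin{lem}[Truncation of a gradient]\label{lem:trunc}
For every $\delta>0$ there exists $C_\delta$, only depending on $d$ and $\delta$, with the following property. Let $W\in C^\infty(\T)$, $p=\nabla W$ and $h>0$. There exists a Lipschitz continuous function $\zeta:\T\to[0,1]$ such that $G=\zeta p$ satisfies
\begin{equation}\label{eq:cost}
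\|p-G\|_1+h\|\nabla G\|_1\le C_\delta\,h\,\|D^2W\|_1,
\end{equation}
and such that, for all $\alpha<\beta$ and every positive periodic function $\psi$ with $|\nabla\psi|\le\psi/h$,
\begin{equation}\label{eq:absorb}
\int_{\{\alpha<W<\beta\}}\psi\,|\nabla G|\dd z\le\delta\int\psi\dd\Gamma_{\alpha,\beta},
\end{equation}
where $\Gamma_{\alpha,\beta}$ is the measure
\[
\dd\Gamma_{\alpha,\beta}=\frac{\beta-\alpha}{h^2}\,(1-\zeta)\,\one_{\{\alpha<W<\beta\}}\dd z
+(1-\zeta)\,|p|\,\one_{\{W=\alpha\}\cup\{W=\beta\}}\dd\mathcal H^{d-1}.
\]
\end{lem}

\begin{proof}
The statement is invariant under dilations, and the period plays no role below, so we take $h=1$. We may assume that $W$ is not constant. In this proof $C$ and $c$ only depend on $d$.

\smallskip
\emph{Step 1: construction.} Let $\widetilde W=W*\eta$, $P=\nabla\widetilde W$, and
\[
s=|W-\widetilde W|+2|p-P|,\qquad r=|D^2W|+|p-P|+|\nabla P| .
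\]
Since $\eta$ is even, $\|s\|_1+\|r\|_1\le C\|D^2W\|_1$. Moreover $|\nabla s|\le Cr$ a.e. For two parameters $\lambda\in(0,1]$ and $m\ge1$, to be chosen later, we set
\[
b(z)=m\int_{\R^d}e^{-\lambda|y|}\,r(z+y)\dd y .
\]
The function $b$ is bounded below by a positive number. With $R=6$, it satisfies
\begin{equation}\label{eq:b}
|\nabla b|\le\lambda b,\qquad\int_{B(z,R)}r\le\frac{e^R}m\,b(z),\qquad\|b\|_1\le Cm\lambda^{-d}\|D^2W\|_1 .
\end{equation}
Let $U=\{|p|>b+s\}$. We define $\zeta=1-(b+s)/|p|$ in $U$ and $\zeta=0$ elsewhere. This function is Lipschitz continuous, and
\begin{equation}\label{eq:zeta}
(1-\zeta)|p|=\min(|p|,b+s),\qquad|\nabla G|\le(Cr+\lambda b)\,\one_U\quad\text{a.e.}
\end{equation}
Once $\lambda$ and $m$ are fixed, this proves \eqref{eq:cost}.

\smallskip
\emph{Step 2: a local lower bound.} We claim that, if $m$ is larger than a constant depending on $d$, then
\begin{equation}\label{eq:claim}
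\Gamma_{\alpha,\beta}(B(z_0,R))\ge c\,b(z_0)\qquad\text{for all }z_0\in U\text{ with }\alpha<W(z_0)<\beta .
\end{equation}
Let $P_0=P(z_0)$. Since $z_0\in U$, we have $|p(z_0)-P_0|<|p(z_0)|/2$, hence $|p(z_0)|<2|P_0|$, and therefore
\begin{equation}\label{eq:good}
b(z_0)<2|P_0|,\qquad|W(z_0)-\widetilde W(z_0)|<2|P_0| .
\end{equation}
Let $W_0(z)=\widetilde W(z_0)+P_0\cdot(z-z_0)$. Both $W-W_0$ and its gradient have zero mean against $\eta(\cdot-z_0)$. The Poincar\'e inequality, \eqref{eq:b} and \eqref{eq:good} then give
\begin{equation}\label{eq:affine}
\int_{B(z_0,R)}\big(|W-W_0|+|p-P_0|+|D^2W|\big)\le C\int_{B(z_0,R)}|D^2W|\le\frac Cm\,|P_0| .
\end{equation}

Let $e=P_0/|P_0|$. For $y\perp e$ with $|y|<1$, consider the segment $I_y=\{z_0+y+\tau e:\ |\tau|\le5\}$, which lies in $B(z_0,R)$. The supremum of $|W-W_0|+|p-P_0|$ on $I_y$ is at most $C$ times the integral over $I_y$ of the integrand in the left-hand side of \eqref{eq:affine}. By Chebyshev's inequality, for $m$ large there is thus a set $E$ of points $y$, with $\mathcal H^{d-1}(E)\ge c$, such that
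\[
|W-W_0|\le|P_0|/2\quad\text{and}\quad|p-P_0|\le|P_0|/2\qquad\text{on }I_y,\ \text{for all }y\in E .
\]
On these segments, \eqref{eq:b}, \eqref{eq:zeta} and \eqref{eq:good} yield
\begin{equation}\label{eq:onseg}
(1-\zeta)|p|\ge\min(|p|,b)\ge c\,b(z_0),\qquad 1-\zeta\ge c\,b(z_0)/|P_0| .
\end{equation}
Furthermore, on each of these segments $W$ takes all the values of the interval
\[
J=\big[\widetilde W(z_0)-4|P_0|,\ \widetilde W(z_0)+4|P_0|\big].
\]

If $\alpha\in J$ or $\beta\in J$, the corresponding level set of $W$ meets every $I_y$ with $y\in E$. Its intersection with the union of these segments projects onto $E$, so that it has $\mathcal H^{d-1}$-measure at least $c$. Then \eqref{eq:claim} follows from the first bound in \eqref{eq:onseg}.

Otherwise $J\subset(\alpha,\beta)$, because $W(z_0)$ belongs to both intervals. Then $\beta-\alpha\ge8|P_0|$, and $\alpha<W<\beta$ on the part $|\tau|\le1$ of every $I_y$ with $y\in E$. In this case \eqref{eq:claim} follows from the second bound in \eqref{eq:onseg}.

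\smallskip
\emph{Step 3: conclusion.} By \eqref{eq:zeta}, \eqref{eq:claim} and the Fubini--Tonelli theorem,
\begin{align*}
\int_{\{\alpha<W<\beta\}}\psi|\nabla G|
&\le C\int\psi(z_0)\Big(\frac{r(z_0)}{b(z_0)}+\lambda\Big)\Gamma_{\alpha,\beta}(B(z_0,R))\dd z_0\\
&=C\int\Big[\int_{B(z,R)}\psi\Big(\frac rb+\lambda\Big)\Big]\dd\Gamma_{\alpha,\beta}(z)
\le C\Big(\frac1m+\lambda\Big)\int\psi\dd\Gamma_{\alpha,\beta}.
\end{align*}
The last inequality uses \eqref{eq:b} and the fact that $\psi$ and $b$ vary at most by a factor $e^R$ between $z$ and any point of $B(z,R)$. It remains to choose $\lambda$ small and $m$ large.
\end{proof}

The next lemma is a Kato inequality between the discrete and the continuous Laplace operators. Its right-hand side does not depend on the discrete function.

\begin{lem}[Comparison of the diffusion terms]\label{lem:diff}
Let $W\in W^{2,1}(\T)$, let $w=(w_K)_K$ be any periodic family of real numbers, and let $\chi_K=\one_{\{W<w_K\}}$. Then
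\begin{equation}\label{eq:diff}
\mathcal D:=\sum_K|K|\int\omega_K\chi_K\big(\Delta W-(\Delta_\mesh w)_K\big)\dd z\ \ge\ -C\,\frac h\eps\,\|D^2W\|_1 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: reduction.} Let $W_j$ be smooth functions converging to $W$ in $W^{2,1}(\T)$, and let $c_j=\|W_j-W\|_1^{1/2}+1/j$. Then $|W_j-W|<c_j$ outside a set of measure at most $c_j$. By Sard's theorem we can choose regular values $w_K^j\in(w_K-2c_j,w_K-c_j)$ of $W_j$ which are pairwise distinct over one period. Then $\one_{\{W_j<w_K^j\}}\to\chi_K$ in measure, and both sides of \eqref{eq:diff} pass to the limit. We may therefore assume that $W$ is smooth and that the $w_K$ are distinct regular values of $W$. We may also assume that no cell is adjacent to one of its own translates. Indeed, the statement is unchanged when the mesh and the functions are regarded as having a larger period, and the argument below does not depend on the period.

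Let $p=\nabla W$, and let $\zeta$ and $G=\zeta p$ be given by Lemma \ref{lem:trunc}, for a value of $\delta$ fixed at the end of the proof. We write each face as $\sigma=K|L$ with $w_K<w_L$, and we set
\[
n=n_{K,\sigma},\qquad t_\sigma=\frac{w_L-w_K}{d_\sigma}>0,\qquad Z_\sigma=\{w_K<W<w_L\}.
\]
The first identity of \eqref{eq:geom} gives, at every point of $\T$,
\begin{equation}\label{eq:null}
\sum_\sigma|\sigma|\,(\omega_L\chi_L-\omega_K\chi_K)\,n=0 .
\end{equation}

\smallskip
\emph{Step 2: an identity on each face.} We interpolate $w$ linearly on $[x_K,x_L]$ and locate the point where the interpolant equals $W(z)$. More precisely, let $s_\sigma(z)$ be the projection of $(W(z)-w_K)/t_\sigma$ on $[0,d_\sigma]$, and
\[
\omega_\sigma(z)=\omega(z-x_K-s_\sigma(z)n),\qquad
Y_\sigma(z)=\int_{s_\sigma(z)}^{d_\sigma}\omega(z-x_K-sn)\dd s .
\]
The function $Y_\sigma$ is Lipschitz continuous, and
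\[
n\cdot\nabla Y_\sigma=\omega_\sigma-\omega_L-\one_{Z_\sigma}\,\omega_\sigma\,\frac{n\cdot p}{t_\sigma}\quad\text{a.e.}
\]
Since $\omega_\sigma=\omega_K$ where $W<w_K$, and $\omega_\sigma=\omega_L$ where $W>w_L$, this reads
\begin{equation}\label{eq:face}
\omega_L\chi_L-\omega_K\chi_K=\one_{Z_\sigma}\,\omega_\sigma\Big(1-\frac{n\cdot p}{t_\sigma}\Big)-n\cdot\nabla Y_\sigma\quad\text{a.e.}
\end{equation}
A summation by parts and \eqref{eq:face} give
\begin{equation}\label{eq:D1}
-\sum_K|K|\int\omega_K\chi_K(\Delta_\mesh w)_K
=\sum_\sigma|\sigma|\,t_\sigma\int(\omega_L\chi_L-\omega_K\chi_K)
=\sum_\sigma|\sigma|\int_{Z_\sigma}\omega_\sigma\,(t_\sigma-n\cdot p).
\end{equation}

\smallskip
\emph{Step 3: the continuous Laplacian.} We split $\Delta W=\dv(p-G)+\dv G$. The divergence theorem on $\{W<w_K\}$, \eqref{eq:omega} and \eqref{eq:sums} give
\begin{equation}\label{eq:D2}
\sum_K|K|\int\omega_K\chi_K\dv(p-G)\ge\sum_K|K|\int_{\{W=w_K\}}\omega_K(1-\zeta)|p|\dd\mathcal H^{d-1}-\frac C\eps\|p-G\|_1 .
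\end{equation}
For the second part, we multiply \eqref{eq:face} by $|\sigma|\,G\cdot n$, sum over the faces and integrate. The left-hand side vanishes by \eqref{eq:null}, so that
\[
\sum_\sigma|\sigma|\int Y_\sigma\,\nabla G:n\otimes n=\sum_\sigma|\sigma|\int_{Z_\sigma}\omega_\sigma\,\zeta\Big(\frac{(n\cdot p)^2}{t_\sigma}-n\cdot p\Big).
\]
Consequently,
\begin{equation}\label{eq:D3}
\sum_K|K|\int\omega_K\chi_K\dv G=\sum_\sigma|\sigma|\int_{Z_\sigma}\omega_\sigma\,\zeta\Big(\frac{(n\cdot p)^2}{t_\sigma}-n\cdot p\Big)+\int\nabla G:Q,
\end{equation}
where the matrix
\[
Q=\sum_K|K|\,\omega_K\chi_K\,\mathrm I-\sum_\sigma|\sigma|\,Y_\sigma\,n\otimes n
\]
plays the role of the conformity error. By the second identity of \eqref{eq:geom} and the relation $x_L-x_K=d_\sigma n$,
\[
Q=\sum_\sigma|\sigma|\;n\otimes\Big[(\xs-x_K)\Big(\omega_K\chi_K-\frac{Y_\sigma}{d_\sigma}\Big)-(\xs-x_L)\Big(\omega_L\chi_L-\frac{Y_\sigma}{d_\sigma}\Big)\Big].
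\]
The two scalar factors in parentheses vanish where $W>w_L$. They are bounded by $C\omega_Kh/\eps$ where $W<w_K$, and by $C\omega_K$ in $Z_\sigma$. Using \eqref{eq:sums}, we obtain
\begin{equation}\label{eq:Q}
|Q|\le C\sum_\sigma|\sigma|\,h_\sigma\,\omega_K\one_{Z_\sigma}+C\,\frac h\eps\quad\text{a.e.}
\end{equation}

\smallskip
\emph{Step 4: comparison of the normal components.} The face terms of \eqref{eq:D1} and \eqref{eq:D3} add up to
\[
\sum_\sigma|\sigma|\int_{Z_\sigma}\omega_\sigma\Big[\zeta\,\frac{(t_\sigma-n\cdot p)^2}{t_\sigma}+(1-\zeta)\,t_\sigma-n\cdot(p-G)\Big].
\]
The first term in the bracket is nonnegative. For the last one, we use $\one_{Z_\sigma}=\chi_L-\chi_K$ a.e., together with \eqref{eq:null} and \eqref{eq:sums}:
\[
\Big|\sum_\sigma|\sigma|\,\one_{Z_\sigma}\omega_\sigma\,n\Big|
=\Big|\sum_\sigma|\sigma|\big[(\omega_\sigma-\omega_L)\chi_L-(\omega_\sigma-\omega_K)\chi_K\big]n\Big|
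\le C\sum_\sigma|\sigma|\frac{h_\sigma}\eps\,\omega_K\le\frac C\eps .
\]
This term therefore contributes at least $-C\|p-G\|_1/\eps$.

For the middle term, we note that $t_\sigma\ge h_\sigma(w_L-w_K)/h^2$. By \eqref{eq:trace}, the surface integrals in \eqref{eq:D2} can be shared among the faces of each cell, with weights $\theta|\sigma|h_\sigma/d$. Collecting \eqref{eq:D1}--\eqref{eq:Q}, we find
\[
\mathcal D\ge\sum_\sigma|\sigma|\,h_\sigma\Big[c\int\omega_K\dd\Gamma_{w_K,w_L}-C\int_{Z_\sigma}\omega_K|\nabla G|\Big]-\frac C\eps\big(\|p-G\|_1+h\|\nabla G\|_1\big),
\]
where $c$ and $C$ do not depend on $\delta$. We choose $\delta=c/C$. Each bracket is then nonnegative by \eqref{eq:absorb} with $\psi=\omega_K$, and \eqref{eq:cost} gives \eqref{eq:diff}.
\end{proof}

\subsection{The convection terms}\label{sec:convec}

Let $j_\rho=\one_{B(0,\rho)}/|B(0,\rho)|$. For $\mu\ge0$, we define the nonlocal viscosity
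\[
\N v(z)=\mu\int_{\R^d}j_\rho(y)\big(v(z+y)-v(z)\big)\dd y .
\]
Let $\chi=g(v)$, where $g:\R\to[-1,1]$ is nonincreasing. Exchanging $z$ and $z+y$ in half of the integral and using \eqref{eq:omega}, we get, for every $x\in\T$,
\begin{multline}\label{eq:nonlocal}
\int\omega(z-x)\,\chi\,\N v\dd z\\
\ge\frac\mu2\iint\omega(z-x)\,j_\rho(y)\,|v(z+y)-v(z)|\Big(|\chi(z+y)-\chi(z)|-C\frac\rho\eps\Big)\dd y\dd z .
\end{multline}

\begin{lem}[Comparison of the convection terms]\label{lem:convec}
There exist $C_1\ge1$ and $C_2>0$, only depending on $d$, $\theta$ and $\Lambda$, such that the following holds with $\rho=C_1h$, $\mu=C_2/\rho$ and any $\eps\ge\rho$. Let $v\in W^{1,1}(\T)$, let $u=(u_K)_K$ be any periodic family of real numbers, and let $\chi_K=\one_{\{v<u_K\}}$. Then
\begin{equation}\label{eq:convec}
\sum_K|K|\int\omega_K\chi_K\big((\dv_\mesh F(u))_K-\dv f(v)+\N v\big)\dd z\ \ge\ -C\,\frac h\eps\,\|\nabla v\|_1 .
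\end{equation}
\end{lem}

\begin{proof}
We write each face as $\sigma=K|L$ with $u_K\le u_L$, and we set $n=n_{K,\sigma}$, $f_\sigma=f\cdot n$ and $F_\sigma=F_{K,\sigma}(u_K,u_L)$. By monotonicity, $F_\sigma\le f_\sigma(\xi)$ for all $\xi\in[u_K,u_L]$. We define the following functions of $\xi\in\R$, which depend on $\sigma$:
\begin{align*}
D(\xi)&=\one_{\{u_K\le\xi<u_L\}}\big(f_\sigma(\xi)-F_\sigma\big)\ge0,&
\varphi(\xi)&=f_\sigma(\min(\xi,u_K)),\\
\Psi_1(\xi)&=\one_{\{\xi<u_K\}}\big(f_\sigma(u_K)-F_\sigma\big),&
\Psi_2(\xi)&=f_\sigma(\min(\xi,u_L))-\varphi(\xi).
\end{align*}
For any such function $g$, we write $g^\omega=\omega*(g\circ v)$.

\smallskip
\emph{Step 1: splitting over the faces.} By \eqref{eq:geom}, we may subtract $f(v)\cdot n_{K,\sigma}$ from each flux of the cell $K$. Now
\[
\chi_K(f_\sigma(v)-F_\sigma)=\varphi(v)-f_\sigma(u_K)+\Psi_1(v),\qquad(\chi_L-\chi_K)(f_\sigma(v)-F_\sigma)=D(v).
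\]
Hence
\[
\sum_K|K|\int\omega_K\chi_K(\dv_\mesh F(u))_K=\sum_\sigma|\sigma|\big[D^\omega(x_L)+(\varphi+\Psi_1)^\omega(x_L)-(\varphi+\Psi_1)^\omega(x_K)\big].
\]
Since $\chi_K\dv f(v)=\dv f(\min(v,u_K))$, the second identity of \eqref{eq:geom} gives
\[
-\sum_K|K|\int\omega_K\chi_K\dv f(v)=\sum_\sigma|\sigma|\big[(\xs-x_L)\cdot\nabla(\varphi+\Psi_2)^\omega(x_L)-(\xs-x_K)\cdot\nabla\varphi^\omega(x_K)\big].
\]
The terms containing $\varphi$ form the difference of the first order Taylor expansions of $\varphi^\omega(\xs)$ at $x_L$ and at $x_K$. This difference is bounded by $Ch_\sigma^2\eps^{-1}\int\omega_K|\nabla v|$. By \eqref{eq:sums}, the first two terms of \eqref{eq:convec} thus add up to at least
\begin{equation}\label{eq:H1}
\sum_\sigma|\sigma|\Big[D^\omega(x_L)-h_\sigma\sum_{i=1,2}\ \sup_{[x_K,x_L]}|\nabla\Psi_i^\omega|\Big]-C\,\frac h\eps\|\nabla v\|_1 .
\end{equation}

\smallskip
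\emph{Step 2: the increments of $\Psi_i$.} For $\xi<\xi'$ and $i=1,2$, we have
\begin{equation}\label{eq:incr}
|\Psi_i(\xi')-\Psi_i(\xi)|\le D(\xi)+D(\xi')+\Lambda(\xi'-\xi)\big(\one_{\{\xi<u_K\le\xi'\}}+\one_{\{\xi<u_L\le\xi'\}}\big).
\end{equation}
Indeed, $\Psi_2$ is $\Lambda$-Lipschitz continuous, which settles the case $i=2$ when one of the indicators is not zero. When both are zero, the increment of $\Psi_2$ equals $D(\xi')-D(\xi)$.

For $i=1$, the left-hand side vanishes unless $\xi<u_K\le\xi'$, and it then equals $f_\sigma(u_K)-F_\sigma$. If $\xi'<u_L$, this is at most $D(\xi')+\Lambda(\xi'-u_K)$. If $\xi'\ge u_L$, we use
\[
f_\sigma(u_K)-F_\sigma=F_{K,\sigma}(u_K,u_K)-F_{K,\sigma}(u_K,u_L)\le\Lambda(u_L-u_K)\le\Lambda(\xi'-\xi).
\]

\smallskip
\emph{Step 3: absorption.} Let
\[
J_K=\iint\omega_K(z)\,j_\rho(y)\,|v(z+y)-v(z)|\,|\chi_K(z+y)-\chi_K(z)|\dd y\dd z .
\]
Recall that $\omega=\omega^0*\eta_\rho$, that $\nabla\eta_\rho$ has zero mean, and that $|\nabla\eta_\rho|\le Cj_\rho/\rho$. For $x\in[x_K,x_L]$, \eqref{eq:incr} therefore gives
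\begin{align*}
|\nabla\Psi_i^\omega(x)|&\le\frac C\rho\iint\omega^0(z-x)\,j_\rho(y)\,|\Psi_i(v(z+y))-\Psi_i(v(z))|\dd y\dd z\\
&\le\frac{C'}\rho\big(D^\omega(x_L)+J_K+J_L\big),
\end{align*}
where $C'$ does not depend on $\rho\in[h,\eps]$. We take $C_1=\max(1,2C')$. The terms $D^\omega(x_L)$ in \eqref{eq:H1} then have a nonnegative coefficient, and by \eqref{eq:trace} the sum over $\sigma$ in \eqref{eq:H1} is at least
\[
-\frac{2C'd}{\theta\rho}\sum_K|K|J_K .
\]
On the other hand, \eqref{eq:nonlocal} and \eqref{eq:sums} yield
\[
\sum_K|K|\int\omega_K\chi_K\,\N v\ge\frac\mu2\sum_K|K|J_K-C\,\frac{\mu\rho^2}\eps\|\nabla v\|_1 .
\]
With $C_2=4C'd/\theta$ the sums of the $J_K$ cancel, and $\mu\rho^2=C_1C_2h$. This proves \eqref{eq:convec}.
\end{proof}

\subsection{Proof of the error estimate}

From now on, $C$ may also depend on $T$, $\|u_0\|_\infty$ and $\TV(u_0)$. The error is at most $2\|u_0\|_\infty$, so we may assume that $h\ell_\mesh$ and $k$ are small. We fix $\rho$ and $\mu$ as in Lemma \ref{lem:convec}, we let $\eps\in[\rho,1]$, and we set $\kappa=h_{\min}^3$.

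For $\tau>0$, let $v^0$ solve
\begin{equation}\label{eq:v0}
v^0-\tau\Delta A_\kappa(v^0)=u_0 ,
\end{equation}
and let $v^n$, for $n=1,\dots,N$, solve
\begin{equation}\label{eq:vn}
\frac{v^n-v^{n-1}}k+\dv f(v^n)-\Delta A_\kappa(v^n)-\N v^n=0 .
\end{equation}
We write $W^n=A_\kappa(v^n)$ and
\[
M=1+\|\Delta W^0\|_1=1+\|v^0-u_0\|_1/\tau .
\]
Lemmas \ref{lem:reg} and \ref{lem:visc} in the appendix show that $W^n\in H^2(\T)$, $\int v^n=\int u_0$, $\|\nabla v^n\|_1\le\TV(u_0)$, and
\begin{align}
\sum_{n=1}^Nk\,\|D^2W^n\|_1&\le C\,\ell_\mesh M,\label{eq:reg}\\
\|v^n-\ub(t_n)\|_1&\le\|v^0-u_0\|_1+C\Big(\eps+\frac h\eps+k^{1/2}M\Big).\label{eq:visc}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let
\[
E^n=\sum_K|K|\int\omega_K(z)\,\big(u_K^n-v^n(z)\big)^+\dd z .
\]
Fix $n\ge1$, and let $w_K=A_\kappa(u_K^n)$. Since $A_\kappa$ is increasing,
\[
\chi_K:=\one_{\{v^n<u_K^n\}}=\one_{\{W^n<w_K\}} .
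\]
We have $(u_K^n-v^n)^+=\chi_K(u_K^n-v^n)$ and $(u_K^{n-1}-v^{n-1})^+\ge\chi_K(u_K^{n-1}-v^{n-1})$. Subtracting \eqref{eq:vn} from \eqref{eq:scheme}, and writing $A(u^n)=w-\kappa u^n$, we get
\begin{align*}
\frac{E^n-E^{n-1}}k\le{}&-\sum_K|K|\int\omega_K\chi_K\big((\dv_\mesh F(u^n))_K-\dv f(v^n)+\N v^n\big)\\
&-\sum_K|K|\int\omega_K\chi_K\big(\Delta W^n-(\Delta_\mesh w)_K\big)+\kappa\|\Delta_\mesh u^n\|_1 .
\end{align*}
By \eqref{eq:trace} and the maximum principle, the last term is at most $C\kappa h_{\min}^{-2}\le Ch$. We apply Lemmas \ref{lem:diff} and \ref{lem:convec} to the other two terms, sum over the time steps and use \eqref{eq:reg}. This gives
\[
E^n\le E^0+C\,\frac{h\,\ell_\mesh}\eps\,M .
\]
Since $\omega_K(z)\le C\omega(z-x)$ for $x\in K$, \eqref{eq:omega} implies that
\[
E^0\le\|u_0-v^0\|_1+C\eps,\qquad\|(u^n-v^n)^+\|_1\le E^n+C\eps .
\]
The functions $u^n$ and $v^n$ have the same mean, hence $\|u^n-v^n\|_1=2\|(u^n-v^n)^+\|_1$. Together with \eqref{eq:visc}, we obtain
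\begin{equation}\label{eq:final}
\|u^n-\ub(t_n)\|_1\le C\Big(\|v^0-u_0\|_1+\eps+\Big(\frac{h\,\ell_\mesh}\eps+k^{1/2}\Big)M\Big).
\end{equation}

If $\Delta A(u_0)$ is a measure, we take $\tau=h$. Lemma \ref{lem:init} gives $\|v^0-u_0\|_1\le Ch$, and thus $M\le C$, where $C$ now also depends on the norm of this measure. The choice $\eps=(h\ell_\mesh)^{1/2}$ in \eqref{eq:final} proves \eqref{eq:main}.

In the general case we take $\eps=(h\ell_\mesh)^{1/3}+k^{1/4}$ and $\tau=\eps^2$. Lemma \ref{lem:init} gives $\|v^0-u_0\|_1\le C\eps$ and $M\le C/\eps$, so that \eqref{eq:final} proves \eqref{eq:mainBV}.
\end{proof}

\section{Conclusion and perspectives}\label{sec:concl}

For degenerate convection--diffusion equations, the monotone TPFA scheme has the same order $1/2$ as the vanishing viscosity method, with a logarithmic factor if $d\ge2$. This holds on every regular admissible mesh, although no bound on the total variation of the discrete solution is available there. The comparison of normal components of \cite{EGH24} supplies the positivity needed in the doubling of variables, and Lemma \ref{lem:trunc} absorbs the conformity error.

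Several questions remain open. The logarithm only comes from the estimate of $D^2W$ by $\Delta W$ in $L^1$, and we do not know whether it can be removed. We do not claim that the exponents in \eqref{eq:mainBV} are sharp. Finally, we have only treated periodic problems and implicit time stepping. Boundary conditions would require a replacement for the translation invariance on which the appendix relies.

\appendix

\section{The auxiliary semi-discrete problem}\label{sec:app}

For $\kappa\in(0,1]$ and $\mu\ge0$, let
\[
\B_{\kappa,\mu}v=\dv f(v)-\Delta A_\kappa(v)-\N v,\qquad
v\in X_\kappa=\{v\in H^1(\T)\cap L^\infty(\T):\ A_\kappa(v)\in H^2(\T)\}.
\]
We use the following classical facts, which also hold with $f=0$.

For $g\in L^\infty(\T)$ and $\tau>0$, the uniformly elliptic equation $v+\tau\B_{\kappa,\mu}v=g$ has a unique solution $v\in X_\kappa$, and this solution satisfies $\int v=\int g$ and $\|v\|_\infty\le\|g\|_\infty$. Kato's inequality gives
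\begin{equation}\label{eq:accr}
\|v-v'\|_1\le\|v-v'+\tau(\B_{\kappa,\mu}v-\B_{\kappa,\mu}v')\|_1\qquad\text{for all }v,v'\in X_\kappa .
\end{equation}
By translation invariance, it follows that $\TV(v)\le\TV(g)$.

The operator $\B_{\kappa,0}$ generates the $L^1$-contraction semigroup $S_\kappa$. By the theorem of Crandall and Liggett \cite{CL}, the implicit Euler approximations converge to this semigroup, and
\begin{equation}\label{eq:CL}
\|(\mathrm I+k\B_{\kappa,0})^{-n}g-S_\kappa(t_n)g\|_1\le2\,(t_nk)^{1/2}\,\|\B_{\kappa,0}\,g\|_1\qquad\text{for }g\in X_\kappa .
\end{equation}

In particular, the solutions of \eqref{eq:v0}--\eqref{eq:vn} exist and satisfy
\[
\int v^n=\int u_0,\qquad\|v^n\|_\infty\le\|u_0\|_\infty,\qquad\|\nabla v^n\|_1\le\TV(u_0).
\]
Since $\mu\rho=C_2$, we also have
\begin{equation}\label{eq:lower}
\|\dv f(v)\|_q+\|\N v\|_q\le C\|\nabla v\|_q\qquad(q=1,2).
\end{equation}

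\begin{lem}[Estimate of the second derivatives]\label{lem:reg}
The bound \eqref{eq:reg} holds.
\end{lem}

\begin{proof}
By \eqref{eq:accr} and \eqref{eq:lower},
\[
\|v^n-v^{n-1}\|_1\le\|v^1-v^0\|_1\le k\|\B_{\kappa,\mu}v^0\|_1\le CkM .
\]
Equation \eqref{eq:vn} then gives $\|\Delta W^n\|_1\le CM$, which concludes the proof if $d=1$.

Let $d\ge2$. Testing \eqref{eq:vn} with $v^n$ gives $\sum_nk\|\nabla v^n\|_2^2\le C/\kappa$. We then test it with $W^n-W^{n-1}$, and we use
\[
(v^n-v^{n-1})(W^n-W^{n-1})\ge\max\Big(\kappa|v^n-v^{n-1}|^2,\ \frac{|W^n-W^{n-1}|^2}{\Lambda+1}\Big).
\]
With Young's inequality and \eqref{eq:lower}, this yields
\[
\kappa\sum_nk\,\Big\|\frac{v^n-v^{n-1}}k\Big\|_2^2\le\|\nabla W^0\|_2^2+C\sum_nk\|\nabla v^n\|_2^2\le CM+\frac C\kappa .
\]
Here we have used $\|\nabla W^0\|_2^2=-\int(W^0-A(0))\Delta W^0\le CM$. Returning to \eqref{eq:vn}, we get $\sum_nk\|\Delta W^n\|_2^2\le CM\kappa^{-2}$.

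For $1<q\le2$, the Calder\'on--Zygmund inequality reads $\|D^2W\|_q\le C(q-1)^{-1}\|\Delta W\|_q$ (see \cite{Stein}). We take $1/q=1-\vartheta/2$ with $\vartheta=1/\ell_\mesh$, so that $q-1\ge\vartheta/2$. H\"older's inequality in space and time gives
\[
\sum_nk\|D^2W^n\|_1\le\frac C\vartheta\Big(\sum_nk\|\Delta W^n\|_1\Big)^{1-\vartheta}\Big(\sum_nk\|\Delta W^n\|_2^2\Big)^{\vartheta/2}\le C\,\ell_\mesh M\kappa^{-\vartheta}.
\]
Since $\kappa=h_{\min}^3$, we have $\kappa^{-\vartheta}\le e^3$.
\end{proof}

\begin{lem}[Distance to the entropy solution]\label{lem:visc}
The bound \eqref{eq:visc} holds.
\end{lem}

\begin{proof}
We adapt the argument of \cite{Carrillo,EK} to the implicit Euler iterates. Let $0<\kappa'\le\kappa$ and $\mu\ge0$. Let $(v^n)$ and $(\widetilde v^n)$ be the iterates associated with $\B_{\kappa,\mu}$ and $\B_{\kappa',0}$, both starting from the same $g\in L^\infty(\T)\cap BV(\T)$. We claim that
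\begin{equation}\label{eq:twovisc}
\|v^n-\widetilde v^n\|_1\le C\Big(\eps+\frac{\kappa+\mu\rho^2}\eps\Big)\TV(g).
\end{equation}

Let $V=A_{\kappa'}(v^n)$, $\widetilde V=A_{\kappa'}(\widetilde v^n)$ and $H_\delta(s)=\min(1,s^+/\delta)$. We test the equation of $v^n(z)$ and that of $\widetilde v^n(x)$ with
\[
\Phi(x,z)=H_\delta\big(V(z)-\widetilde V(x)\big)\,\omega(z-x),
\]
integrate in both variables and subtract. Since $\iint\nabla V(z)\cdot\nabla_x\Phi=\iint\nabla\widetilde V(x)\cdot\nabla_z\Phi=0$, the terms in $A_{\kappa'}$ add up to
\[
\iint\big(\nabla V(z)-\nabla\widetilde V(x)\big)\cdot(\nabla_x+\nabla_z)\Phi=\iint H_\delta'\,\big|\nabla V(z)-\nabla\widetilde V(x)\big|^2\,\omega\ge0 .
\]
Since $\nabla v^n\cdot\nabla V\ge0$, the remaining viscous term satisfies
\[
(\kappa-\kappa')\iint\nabla v^n\cdot\nabla_z\Phi\ge-\frac\kappa\eps\TV(g).
\]

We now let $\delta\to0$. The convection terms become the integral of
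\[
\omega(z-x)\,(\dv_x+\dv_z)\big[f(\max(v^n(z),\widetilde v^n(x)))-f(\widetilde v^n(x))\big],
\]
which is zero. By \eqref{eq:nonlocal} with $\chi=-\one_{\{v^n>\widetilde v^n(x)\}}$, the nonlocal term is at least $-C\mu\rho^2\TV(g)/\eps$. Hence $\iint\omega(z-x)(v^n(z)-\widetilde v^n(x))^+$ increases by at most $Ck(\kappa+\mu\rho^2)\TV(g)/\eps$ at each time step. With \eqref{eq:omega} and the equality of the means, this proves \eqref{eq:twovisc}.

We first apply \eqref{eq:twovisc} with $\mu=0$ and $g=u_0$. Letting the time step and then $\kappa'$ tend to $0$, and using \eqref{eq:vv}, we get
\[
\|S_\kappa(t)u_0-\ub(t)\|_1\le C(\eps+\kappa/\eps)\qquad\text{for }t\in[0,T].
\]
We then apply it with $\kappa'=\kappa$, $g=v^0$ and the value of $\mu$ given by Lemma \ref{lem:convec}. Together with \eqref{eq:CL} and \eqref{eq:lower}, it gives
\[
\|v^n-S_\kappa(t_n)v^0\|_1\le C\big(\eps+h/\eps+k^{1/2}M\big).
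\]
Since $S_\kappa(t_n)$ is a contraction and $\kappa\le h$, \eqref{eq:visc} follows.
\end{proof}

\begin{lem}[Approximation of the initial datum]\label{lem:init}
The solution of \eqref{eq:v0} satisfies $\|v^0-u_0\|_1\le C\tau^{1/2}$. If $\Delta A(u_0)$ is a finite measure, then $\|v^0-u_0\|_1\le C(\kappa+\tau)$, where $C$ also depends on the norm of this measure.
\end{lem}

\begin{proof}
Let $e=v^0-u_0=\tau\Delta W^0$. We have $\TV(e)\le2\TV(u_0)$ and $\|\nabla W^0\|_1\le C$. For every $s>0$,
\[
\|e\|_1\le\|e-e*\eta_s\|_1+\|e*\eta_s\|_1\le Cs+C\tau/s ,
\]
and the choice $s=\tau^{1/2}$ gives the first bound.

For the second one, define $\widehat v\in X_\kappa$ by
\[
A_\kappa(\widehat v)=A(u_0)*\eta_{\kappa^2}+\kappa\,u_0*\eta_\kappa .
\]
Then $\|\Delta A_\kappa(\widehat v)\|_1\le C$, because $\Delta A(u_0)$ is a measure and $\|\Delta(u_0*\eta_\kappa)\|_1\le C\TV(u_0)/\kappa$. Moreover,
\[
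\|\widehat v-u_0\|_1\le\kappa^{-1}\|A_\kappa(\widehat v)-A_\kappa(u_0)\|_1\le C\kappa .
\]
By \eqref{eq:accr} with $f=0$ and $\mu=0$,
\[
\|v^0-\widehat v\|_1\le\|u_0-\widehat v\|_1+\tau\|\Delta A_\kappa(\widehat v)\|_1\le C(\kappa+\tau),
\]
and the triangle inequality concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E.~Acerbi and N.~Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.}, 86:125--145, 1984.

\bibitem{Carrillo} J.~Carrillo. Entropy solutions for nonlinear degenerate problems. \emph{Arch. Ration. Mech. Anal.}, 147:269--361, 1999.

\bibitem{CP} G.-Q. Chen and B.~Perthame. Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 20:645--668, 2003.

\bibitem{CCL} B.~Cockburn, F.~Coquel, and P.~LeFloch. An error estimate for finite volume methods for multidimensional conservation laws. \emph{Math. Comp.}, 63:77--103, 1994.

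\bibitem{CG} B.~Cockburn and G.~Gripenberg. Continuous dependence on the nonlinearities of solutions of degenerate parabolic equations. \emph{J. Differential Equations}, 151:231--251, 1999.

\bibitem{CL} M.~G. Crandall and T.~M. Liggett. Generation of semi-groups of nonlinear transformations on general Banach spaces. \emph{Amer. J. Math.}, 93:265--298, 1971.

\bibitem{EK} S.~Evje and K.~H. Karlsen. An error estimate for viscous approximate solutions of degenerate parabolic equations. \emph{J. Nonlinear Math. Phys.}, 9:262--281, 2002.

\bibitem{book} R.~Eymard, T.~Gallou\"et, and R.~Herbin. Finite volume methods. In \emph{Handbook of Numerical Analysis}, vol.~VII, pages 713--1020. North-Holland, 2000.

\bibitem{EGH02} R.~Eymard, T.~Gallou\"et, and R.~Herbin. Error estimate for approximate solutions of a nonlinear convection-diffusion problem. \emph{Adv. Differential Equations}, 7:419--440, 2002.

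\bibitem{EGH06} R.~Eymard, T.~Gallou\"et, and R.~Herbin. A cell-centred finite-volume approximation for anisotropic diffusion operators on unstructured meshes in any space dimension. \emph{IMA J. Numer. Anal.}, 26:326--353, 2006.

\bibitem{EGH24} R.~Eymard, T.~Gallou\"et, and R.~Herbin. Optimal error bounds for the two point flux approximation finite volume scheme. arXiv:2405.16985, 2024.

\bibitem{EGHM} R.~Eymard, T.~Gallou\"et, R.~Herbin, and A.~Michel. Convergence of a finite volume scheme for nonlinear degenerate parabolic equations. \emph{Numer. Math.}, 92:41--82, 2002.

\bibitem{KKR} K.~H. Karlsen, U.~Koley, and N.~H. Risebro. An error estimate for the finite difference approximation to degenerate convection-diffusion equations. \emph{Numer. Math.}, 121:367--395, 2012.

\bibitem{KRS1} K.~H. Karlsen, N.~H. Risebro, and E.~B. Storr{\o}sten. $L^1$ error estimates for difference approximations of degenerate convection-diffusion equations. \emph{Math. Comp.}, 83:2717--2762, 2014.

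\bibitem{KRS2} K.~H. Karlsen, N.~H. Risebro, and E.~B. Storr{\o}sten. On the convergence rate of finite difference methods for degenerate convection-diffusion equations in several space dimensions. \emph{ESAIM Math. Model. Numer. Anal.}, 50:499--539, 2016.

\bibitem{KU} K.~H. Karlsen and S.~Ulusoy. Stability of entropy solutions for L\'evy mixed hyperbolic-parabolic equations. \emph{Electron. J. Differential Equations}, 2011(116):1--23, 2011.

\bibitem{Kuz} N.~N. Kuznetsov. Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation. \emph{USSR Comput. Math. Math. Phys.}, 16(6):105--119, 1976.

\bibitem{MV} B.~Merlet and J.~Vovelle. Error estimate for finite volume scheme. \emph{Numer. Math.}, 106:129--155, 2007.

\bibitem{Sabac} F.~\c{S}abac. The optimal convergence rate of monotone finite difference methods for hyperbolic conservation laws. \emph{SIAM J. Numer. Anal.}, 34:2306--2318, 1997.

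\bibitem{Stein} E.~M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{VH} A.~I. Vol'pert and S.~I. Hudjaev. Cauchy's problem for degenerate second order quasilinear parabolic equations. \emph{Math. USSR-Sb.}, 7:365--387, 1969.

\end{thebibliography}

\end{document}
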